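\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}

\title{Universality of interacting spanning trees:\\ $\SLE_8$ and the free symplectic fermion}
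\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We reweight the uniform spanning tree by an arbitrary translation-invariant interaction whose norm is below an explicit threshold. Such measures are in general not determinantal, and Wilson's algorithm does not apply to them. We prove that they nevertheless have the scaling limit of the uniform spanning tree. On the square lattice, in every Jordan domain, the Peano curve converges uniformly to $\SLE_8$ after a deterministic linear change of coordinates, which is not needed for symmetric interactions. In every dimension $d\ge2$, for interactions of finite range, the cumulants of all local fields converge to those of the free symplectic fermion. For the degree field even the normalizing constant is independent of the interaction. The proofs use no multiscale expansion. They rest on a zero-free region and an exact Ohm's law, both valid on every finite graph.
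\end{abstract}

\section{Introduction}

\paragraph{Spanning trees and the free symplectic fermion.}
The scaling limit of the uniform spanning tree (UST) has a geometric and a field-theoretic description. On the geometric side, Lawler, Schramm and Werner \cite{LSW} proved Schramm's conjecture \cite{Sch} that the Peano curve surrounding the planar tree converges to $\SLE_8$. On the field-theoretic side the limit is the free symplectic fermion, a logarithmic conformal field theory of central charge $-2$.

Chiarini, Cipriani, Rapoport and Ruszel \cite{CCRR} expressed the degree field of the UST and the height-one field of the Abelian sandpile through the fermionic Gaussian free field (fGFF). They computed the limiting cumulants of both fields, extending work of D\"urre \cite{Dur}; see also \cite{KW}. Adame-Carrillo and Ruszel \cite{AR} later identified all local fields of the planar fGFF with those of the symplectic fermion. Liu, Peltola and Wu \cite{LPW} related crossing probabilities of the UST to logarithmic correlation functions.

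\paragraph{Universality beyond solvable models.}
A main theme of \cite{CCRR} is that these limits should be universal. There, as in \cite{BLR,EJ,KW,YY}, universality is tested by changing the graph. The tree is then still determinantal, its fermions are still free, and its branches are still loop-erased random walks. The physical principle says more: the limit should survive a change of the local \emph{Hamiltonian}, for instance a reward for leaves or a penalty for corners. Such a change destroys all three structures.

For the Ising and dimer models, correlation functions of non-solvable perturbations have been controlled by the fermionic renormalization group \cite{GGM,GMT}. Boundaries are a serious difficulty for that method \cite{AGG}, and this matters for interfaces, since exploring a curve creates a fractal boundary; see \cite{GP}. A recent preprint \cite{OAI} obtains $\SLE_3$ for the Ising model with weak bond disorder. We know of no earlier proof of conformal invariance for a Gibbs perturbation of the UST outside the determinantal class.

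\paragraph{Aim, results of the paper and novelty.}
We prove universality with respect to the Hamiltonian for both descriptions of the limit. We give a spanning tree $T$ the weight
\[
\exp\Big(\sum_{S\subseteq T}J_S\Big),\qquad\text{where}\qquad \|J\|:=\sup_e\sum_{S\ni e}25^{|S|}\,|J_S|<1 .
\]
Here $S$ runs over finite sets of edges and $J$ is real and translation invariant. An example on $\Z^2$ is the weight $\exp\big(\lambda\sum_v\binom{\deg_T v}{2}\big)$ with $|\lambda|<1/3750$. No parameter has to be tuned. We first state the results informally; precise versions are in Section~\ref{sec:results}.

\begin{theorem}
There is a positive definite matrix $\sigma=\sigma(J)$ such that, in the coordinates $x\mapsto\sigma^{-1/2}x$, the Peano curve of the interacting tree on $\Z^2$ converges to chordal $\SLE_8$ in any Jordan domain. The branches of the tree have the same joint limit as those of the UST.
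\end{theorem}

This is Theorem~\ref{thm:sle} with Corollary~\ref{cor:branches}. The interaction may have infinite range and need not have any reflection or rotation symmetry. The second result (Theorem~\ref{thm:cum} and Corollary~\ref{cor:degree}) extends the cumulant formulas of \cite{CCRR}, in their form for test functions, to interacting fermions.

\begin{theorem}
Let $d\ge2$ and let $J$ have finite range. Tested against functions with disjoint supports, the joint cumulants of arbitrary local fields converge to sums over cyclic permutations of products of double gradients of the Green's function of $-\operatorname{div}\sigma\nabla$. If $J$ has the symmetries of $\Z^d$, the limit for the degree field is exactly the one found for the UST in \cite{CCRR}.
\end{theorem}

Both theorems come from a statement about finite graphs (Theorem~\ref{thm:ohm}). Kirchhoff's formula says that averaging over the UST solves the electrical network problem. We show that averaging over an \emph{interacting} tree solves this problem for a non-local conductance matrix $A_J$, and that $\|A_J-I\|\le1/4$ on every graph.

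The bound is obtained by viewing the partition function as a polynomial in the fermionic covariance, and showing that it has no zeros in a ball for the operator norm. No decay of the covariance is needed, so rough boundaries cost nothing. Uniform analyticity then reduces the convergence $A_J\to\sigma$ to a statement about single diagrams. Two further arguments replace Wilson's algorithm, on which the uniform convergence in \cite{LSW} relies. They are needed because convergence of driving functions does not imply convergence of curves \cite{SS}.

Several ingredients are borrowed.
\begin{itemize}
\item The contraction of polynomials is due to Asano and Ruelle \cite{Asa,Rue}, and its Schur product form is in \cite{Hin}. Lemma~\ref{lem:spin} is an induction in the style of Dobrushin \cite{Dob}.
\item Deducing operator bounds from a zero-free region is familiar from the theory of spectral independence \cite{CLV}.
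\item The bound for bridgeless diagrams goes back to Bai and Silverstein \cite{BS}. We use the operator factorization of Mingo and Speicher \cite{MS}.
\item The martingale observable and its use are those of \cite{LSW}, and the compactness criterion is that of \cite{AB}.
\item Treating a gradient interaction by homogenization is an idea of Naddaf and Spencer \cite{NS} in the bosonic setting, where the mechanism is convexity.
\end{itemize}

\paragraph{Open problems and further research.}
Our results are for weak interactions, and we did not optimize the threshold. It would be interesting to know how far the UST phase extends. We also leave open a rate of convergence, and a pointwise version of the cumulant asymptotics.

\paragraph{Structure of the paper.}
Section~\ref{sec:notation} defines the model and Section~\ref{sec:results} states the results. All proofs are in Section~\ref{sec:proofs}. Section~\ref{sec:general} comments on other graphs.

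\section{Notation and Preliminaries}\label{sec:notation}

\paragraph{Graphs and forms.}
Let $\G=(\Lambda,E)$ be a finite connected graph, with loops and multiple edges allowed, and with an orientation fixed for each edge. A \emph{form} is an element of $\ell^2(E)$. A \emph{gradient} is a form $\nabla u(e)=u(e^+)-u(e^-)$, and a \emph{flow} is a form orthogonal to all gradients. The orthogonal projection $M$ onto gradients is the transfer current matrix. For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_1$ is the trace norm, and $K_S$ is the principal submatrix of $K$ indexed by $S$.

For a spanning tree $T$, let $P_T\mu$ be the unique gradient that agrees with the form $\mu$ on $T$. Thus the sum of $P_T\mu$ along any path equals the sum of $\mu$ along the path in $T$ with the same endpoints. By transposition, $(I-P_T^\top)\mu$ is the unique flow that agrees with $\mu$ off $T$.

Put $\omega_e=\one_{\{e\in T\}}$ and $\omega_S=\prod_{e\in S}\omega_e$, and let $\E_0$ be the UST expectation. Then \cite{BP,BCHS,CCRR}
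\begin{equation}\label{eq:BP}
\E_0[\omega_S]=\det M_S=\langle\zeta_S\rangle,\qquad \zeta_S:=\prod_{e\in S}\nabla\psi(e)\nabla\bar\psi(e),
\end{equation}
where $\langle\cdot\rangle$ is the fGFF state.

\paragraph{Interacting spanning trees.}
\begin{definition}
An \emph{interaction} on a set of edges is a family $J=(J_S)$ of complex numbers indexed by its finite non-empty subsets. Its norm is $\|J\|=\sup_e\sum_{S\ni e}25^{|S|}|J_S|$. On a finite graph we put $H_J=\sum_SJ_S\omega_S$. For real $J$ we define
\[
\PP_J(T)\propto e^{H_J(T)},
\]
with expectation $\E_J$ and joint cumulants $\kappa_J$.
\end{definition}

If the values $\omega_e\in[0,1]$ are fixed outside a finite set $E'$, the Hamiltonian becomes, up to a constant, that of the \emph{frozen} interaction
\begin{equation}\label{eq:freeze}
J'_{S'}=\sum_{S:\,S\cap E'=S'}J_S\,\omega_{S\setminus E'},\qquad\text{which satisfies }\|J'\|\le\|J\|.
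\end{equation}
In particular, conditioning $\PP_J$ on the states of some edges gives the measure $\PP_{J'}$ on the graph in which those edges are contracted or deleted.

Expand $e^{H_J(\omega)}=\sum_{S\subseteq E}c_S\,\omega_S$ on $\{0,1\}^E$. For \emph{any} complex $E\times E$ matrix $K$ we define
\begin{equation}\label{eq:Z}
Z_J(K):=\sum_{S\subseteq E}c_S\det K_S .
\end{equation}
By \eqref{eq:BP}, $Z_J(M)=\E_0[e^{H_J}]$. The right side of \eqref{eq:Z} is linear in the weight $e^{H_J}$. For a product weight $\prod_e(1+t_e\omega_e)$ it equals $\det(I+tK)$, where $t=\operatorname{diag}(t_e)$. Product weights span all functions of $\omega$.

\paragraph{Lattice graphs.}
Orient the edges of $\Z^d$ in the coordinate directions $e_1,\dots,e_d$. A \emph{lattice graph} is a connected graph obtained from a finite subgraph of $\Z^d$ by identifying some vertices. A translation-invariant interaction $J$ on $\Z^d$ induces one on a lattice graph through \eqref{eq:freeze}, once a \emph{boundary condition} $\omega_e\in\{0,1\}$ is chosen on the remaining edges. We still write $\PP_J$ for the resulting measure. Boundary conditions are arbitrary throughout. The \emph{range} of $J$ is the supremum of the diameters of the sets $S$ with $J_S\neq0$.

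Lattice graphs $\G_\eps$ \emph{fill} an open set $\Omega\subseteq\R^d$ if, for each compact subset of $\Omega$ and all small $\eps$, every $x\in\Z^d$ with $\eps x$ in that subset is an unidentified vertex of $\G_\eps$ with all its $2d$ edges. We embed forms isometrically in $L^2(\R^d;\C^d)$ by
\[
(\iota_\eps\mu)_i=\eps^{-d/2}\mu(x,x+e_i)\quad\text{on }\eps(x+[0,1)^d).
\]
Matrices are extended by zero to all edges of $\Z^d$. We say that $A_\eps\to\mathcal A$ \emph{macroscopically on $\Omega$} if $\iota_\eps A_\eps\iota_\eps^*\phi\to\mathcal A\phi$ in $L^2(\R^d;\C^d)$ for all $\phi\in L^2(\Omega;\C^d)$.

\paragraph{Dobrushin domains and the Peano curve.}
The segments joining each vertex of $\Z^2$ to its four nearest dual vertices will be called \emph{sides}. They tile the plane by squares, each with a primal and a dual diagonal. A \emph{Dobrushin domain} $(D;a,b)$ is a Jordan domain bounded by two sides, with midpoints $a$ and $b$, a simple primal path $\alpha$ and a simple dual path $\beta$. Both paths run from the side of $a$ to the side of $b$. The associated lattice graph has the edge set $E$ of all primal edges with midpoint in $D$, and the vertices of $\alpha$ are identified. Its planar dual is obtained in the same way from $\beta$. A spanning tree $T$ and its dual $T^*$ give two trees $T\cup\alpha$ and $T^*\cup\beta$.

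The following description is standard \cite[Section 4]{LSW}. The two trees and the sides cut $\overline D$ into triangles. These form a single chain $\Delta_1,\dots,\Delta_m$, in which consecutive triangles share a side. The \emph{Peano curve} $\gamma$ joins the midpoints $a=a_0,a_1,\dots,a_m=b$ of these sides. For $k<m$, the interior of $\Delta_{k+1}\cup\dots\cup\Delta_m$ is a Dobrushin domain $(D_k;a_k,b)$. Its boundary paths $\alpha_k$ and $\beta_k$ are the paths in the two trees from the side of $a_k$ to the side of $b$. At each step one of them gains or loses an edge at its beginning. By \eqref{eq:freeze}, given $a_0,\dots,a_k$, the tree in $D_k$ has law $\PP_J$ with a new boundary condition.

For primal vertices we write $z\preceq v$ if the path in $T\cup\alpha$ from $z$ to the last vertex of $\alpha$ passes through $v$. If $z\in D_k$ and $v\in\alpha_k$, this event has the same meaning in $D_k$ as in $D$. The same notation is used for dual vertices. Curves are compared in the uniform distance modulo increasing reparametrization.

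\paragraph{Loewner chains.}
We use the equation $\partial_tg_t=2/(g_t-W_t)$ in the upper half-plane $\HH$, with piecewise continuous $W$, and the following facts \cite[Chapters 3 and 4]{Law}.
\begin{itemize}
\item[(L1)] The hull added during $[s,t]$, seen after applying $g_s$, has radius about $W_s$ comparable to $\sqrt{t-s}+\sup_{[s,t]}|W-W_s|$. The map $g_t\circ g_s^{-1}$ moves points by at most three times this radius.
\item[(L2)] If driving functions converge uniformly, so do the solutions, as long as the limiting solution stays away from the driving function.
\end{itemize}
For $W=\sqrt8B$, with $B$ a Brownian motion, we also use the following \cite{LSW,RS}.
\begin{itemize}
\item[(L3)] The chain is generated by a continuous space-filling curve $\Gamma$, the $\SLE_8$, which tends to infinity. Its hulls are $\Gamma[0,t]$, and $\Gamma(t)=g_t^{-1}(W_t)$. A fixed point of $\HH$ is almost surely visited exactly once. The map $(t,w)\mapsto g_t^{-1}(w)$ is continuous on $[0,\infty)\times\overline\HH$, by \cite[Corollary 2.4]{Pom}.
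\end{itemize}

\section{Results}\label{sec:results}

The first theorem holds on every finite connected graph. For $J=0$ it reduces to Kirchhoff's formula $\E_0[P_T]=M$; see \cite{Lyo}.

\begin{theorem}[Ohm's law]\label{thm:ohm}
If $\|J\|<1$, then $\E_0[e^{H_J}]\ne0$. If moreover $J$ is real, there is a real symmetric $E\times E$ matrix $A_J$ with $\|A_J-I\|\le1/4$ such that $\overline P:=\E_J[P_T]$ has the following properties: $\|\overline P\|\le2$, and for every form $\mu$,
\[
A_J(I-\overline P)\mu\ \text{ is a flow},\qquad A_J^{-1}\overline P^\top\mu\ \text{ is a gradient}.
\]
\end{theorem}

From now on $A_J$ is the matrix constructed in the proof. On large scales it acts as a constant conductivity.

\begin{theorem}[Effective conductivity]\label{thm:hom}
Let $d\ge2$. To each translation-invariant $J$ on $\Z^d$ with $\|J\|<1$ there corresponds a symmetric $d\times d$ matrix $\sigma(J)$, holomorphic in $J$ and real for real $J$, with $\|\sigma(J)-I\|\le1/4$ and the following property. If lattice graphs $\G_\eps$ fill $\Omega$, then $A_J\to\sigma(J)$ macroscopically on $\Omega$. If $J$ is invariant under the symmetries of $\Z^d$, then $\sigma(J)$ is a multiple of the identity.
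\end{theorem}

We now come to the main result.

\begin{theorem}[Convergence to $\SLE_8$]\label{thm:sle}
Let $J$ be a real translation-invariant interaction on $\Z^2$ with $\|J\|<1$, and put $L=\sigma(J)^{-1/2}$. Let $D$ be a bounded Jordan domain with distinct boundary points $a,b$. Let $D^\eps$ be Dobrushin domains of $\eps\Z^2$ whose paths $\alpha^\eps,\beta^\eps$ converge, as curves, to the two arcs of $\partial D$ from $a$ to $b$. Let $\gamma^\eps$ be the Peano curve under $\PP_J$. Then $L\gamma^\eps$ converges in law, in the uniform distance on curves, to chordal $\SLE_8$ in $LD$ from $La$ to $Lb$.
\end{theorem}

\begin{corollary}\label{cor:branches}
In the same setting fix $z_1,\dots,z_n\in D$. Consider the paths in $T\cup\alpha^\eps$ from vertices nearest to these points to the last vertex of $\alpha^\eps$. Their images under $L$ converge jointly with $L\gamma^\eps$. The limit is the same as for the UST in $(LD;La,Lb)$ with the points $Lz_1,\dots,Lz_n$.
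\end{corollary}

We turn to local fields. Let $U\subset\R^d$ be a smooth bounded domain. Let $\G_\eps$ consist of the edges with an endpoint in $U_\eps=U/\eps\cap\Z^d$, with all vertices outside $U_\eps$ identified. A \emph{local field} $O$ is a function of finitely many $\omega_e$, and $O_x$ is its translate by $x$. Expanding $\sum_xO_x$ in the monomials $\omega_S$, $S\ne\emptyset$, defines a translation-invariant interaction $\overline O$. Put
\[
O^\eps(f):=\sum_{x\in\Z^d}f(\eps x)\,O_x,\qquad C_O:=\frac{d}{dt}\Big|_{t=0}\sigma(J+t\overline O).
\]
Let $g_U^\sigma$ be the Dirichlet Green's function of $-\operatorname{div}\sigma(J)\nabla$ in $U$, and $g_U$ that of $-\Delta$.

\begin{theorem}[Scaling limit of the cumulants]\label{thm:cum}
Let $d\ge2$, and let $J$ be real, translation invariant and of finite range, with $\|J\|<1$. Let $n\ge2$, let $O^1,\dots,O^n$ be local fields, and let $f_1,\dots,f_n\in C_c^\infty(U)$ have pairwise disjoint supports. Then
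\begin{multline}\label{eq:cum}
\lim_{\eps\to0}\kappa_J\big(O^{1,\eps}(f_1),\dots,O^{n,\eps}(f_n)\big)\\
=(-1)^{n-1}\sum_{(i_1,\dots,i_n)}\int_{U^n}\operatorname{tr}\prod_{l=1}^n\Big[f_{i_l}(x_l)\,C_{O^{i_l}}\,\nabla^{(1)}\nabla^{(2)}g_U^\sigma(x_l,x_{l+1})\Big]\,dx .
\end{multline}
The sum is over the orderings of $[n]=\{1,\dots,n\}$ with $i_1=1$, and $x_{n+1}=x_1$.
\end{theorem}

These are the cumulants of the quadratic fields $\nabla\theta\cdot C_O\nabla\tilde\theta$ of a free symplectic fermion $(\theta,\tilde\theta)$ with conductivity $\sigma$.

\begin{corollary}[The degree field is not renormalized]\label{cor:degree}
For $\mathcal X_v=\deg_T(v)/2d$ one has $C_{\mathcal X}=\sigma(J)/d$. In particular, if $J$ in Theorem~\ref{thm:cum} has the symmetries of $\Z^d$, then
\[
\lim_{\eps\to0}\kappa_J\big(\mathcal X^\eps(f_i):i\in[n]\big)=-\Big(\frac{-1}d\Big)^n\sum_{\tau}\sum_{\eta}\int_{U^n}\prod_{i=1}^nf_i(x_i)\,\partial^{(1)}_{\eta(i)}\partial^{(2)}_{\eta(\tau(i))}g_U(x_i,x_{\tau(i)})\,dx,
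\]
where $\tau$ runs over the $n$-cycles of $[n]$ and $\eta$ over the maps $[n]\to\{e_1,\dots,e_d\}$.
\end{corollary}

\begin{remark}
Under \eqref{eq:BP}, the Grassmann field $X_vY_v$ that represents the sandpile height-one field in \cite{CCRR} corresponds to the local field $\one_{\{\deg_T v=1\}}/2d$. Theorem~\ref{thm:cum} therefore covers its interacting version too.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Auxiliary results}

Let $F_J(z)=\sum_Sc_S\prod_{e\in S}z_e$, with $c_S$ as in \eqref{eq:Z}. Equivalently,
\begin{equation}\label{eq:F}
F_J(z)=\sum_{\omega\in\{0,1\}^E}e^{H_J(\omega)}\prod_ez_e^{\omega_e}(1-z_e)^{1-\omega_e}.
\end{equation}

\begin{lemma}\label{lem:spin}
If $\|J\|<1$ and $|z_e|\le10$ for all $e$, then $F_J(z)\ne0$.
\end{lemma}

\begin{proof}
Write $[\,\cdot\,]$ for the normalized average with the complex weights in \eqref{eq:F}. We prove by induction on $|E|$, for all such $J$ and $z$, that $F_J(z)\neq0$ and $|[\omega_S]|\le25^{|S|}$. The case $E=\emptyset$ is trivial.

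Fix $e\in E$. For $s\in[0,1]$ let $a(s)$ be the sum \eqref{eq:F} over the other edges, with $\omega_e=s$ in $H_J$, and let $[\,\cdot\,]_s$ be the corresponding average. By \eqref{eq:freeze} and induction, $a(s)\ne0$ and
\[
|a'(s)/a(s)|=\Big|\sum_{S\ni e}J_S[\omega_{S\setminus e}]_s\Big|\le1/25 .
\]
So $q=a(1)/a(0)$ satisfies $|q-1|\le e^{1/25}-1<0.041$, and $F_J(z)=a(0)(1+z_e(q-1))\ne0$. For $S\ni e$,
\[
[\omega_S]=\frac{z_eq}{1+z_e(q-1)}\,[\omega_{S\setminus e}]_1 ,
\]
and the fraction has modulus at most $10.41/0.59<25$.
\end{proof}

\begin{proposition}\label{prop:zero}
If $\|J\|<1$ and $\|K\|<10$, then $Z_J(K)\ne0$.
\end{proposition}

\begin{proof}
Choose $r>1/10$ with $r\|K\|\le1$. The polynomial $F_J(z)\det(I+\operatorname{diag}(w)K)$ is affine in each variable, and has no zero with all $|z_e|<10$ and $|w_e|<r$.

Suppose that $p_0+p_1z+p_2w+p_3zw\ne0$ for $|z|<10$, $|w|<r$. Substituting $z=10s$ and $w=rs$ gives a polynomial in $s$ with no root in the open unit disc. Hence $p_0\ne0$, and the formula for the product of the roots gives $10r|p_3|\le|p_0|$. So $p_0+p_3x\ne0$ for $|x|<10r$. This is the Asano contraction.

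Apply it to the pairs $(z_e,w_e)$ one at a time. The result is $\sum_Sc_S\det K_S\prod_{e\in S}x_e$, which therefore has no zero with all $|x_e|<10r$. Take $x_e=1$.
\end{proof}

For $\|J\|<1$ and $\|K\|\le3$ define the matrices $\Sigma=\Sigma_J(K)$ and $\Pi=\Pi_J(K)$ by
\begin{equation}\label{eq:Sigma}
\frac d{ds}\Big|_{s=0}\log Z_J(K+sN)=\Tr(\Sigma N)\quad\text{for all }N,\qquad\Pi:=\Sigma(I-K\Sigma)^{-1}.
\end{equation}

\begin{lemma}\label{lem:Pi}
Both matrices are holomorphic in $J$, and
\[
\|\Sigma\|\le1/7,\qquad\|\Pi\|\le1/4,\qquad\Sigma=\Pi(I+K\Pi)^{-1}.
\]
They are symmetric if $K$ is. If $\|J\|,\|J'\|\le\theta<1$, then $\|\Pi_J-\Pi_{J'}\|\le\|J-J'\|/(1-\theta)$.
\end{lemma}

\begin{proof}
Let $\mu,\nu$ be unit vectors. Minors are affine under rank-one perturbations, so
\[
Z_J(K+s\mu\nu^*)=Z_J(K)\,(1+s\,\nu^*\Sigma\mu).
\]
This does not vanish for $|s|<7$, whence $\|\Sigma\|\le1/7$ and $\|\Pi\|\le\frac{1/7}{1-3/7}=\frac14$. The identity follows from $I+K\Pi=(I-K\Sigma)^{-1}$. Symmetry follows from $Z_J(K^\top)=Z_J(K)$, and the last bound is Cauchy's estimate.
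\end{proof}

The next lemma is the factorization of \cite{MS}, together with a continuity statement that follows from it.

\begin{lemma}\label{lem:graph}
Let $\mathfrak g$ be a finite connected multigraph without bridges and with a root $o$. To each of its edges $\ell$, oriented arbitrarily, attach a bounded operator $B_\ell$ on $\ell^2(\Z^d)$. Assume that the sum
\[
\mathcal S(B)=\sum_{x:\,V(\mathfrak g)\to\Z^d,\ x_o=0}\ \prod_\ell B_\ell(x_{\ell^-},x_{\ell^+})
\]
has finitely many non-zero terms. Then $|\mathcal S(B)|\le\prod_\ell\|B_\ell\|$. If along a sequence of such families all $B_\ell$ and $B_\ell^\top$ converge strongly, then $\mathcal S(B)$ converges. Its limit is a multilinear function of the limiting operators.
\end{lemma}

\begin{proof}
Let $V$ be the isometry $\delta_x\mapsto\delta_x\otimes\delta_x$. We claim that $\mathcal S(B)=\langle\delta_0,U_N\cdots U_1\delta_0\rangle$, where each $U_j$ acts between tensor powers of $\ell^2(\Z^d)$ in one of three ways: as $V$ on one factor, as $V^*$ on two factors, or as $B_\ell$ or $B_\ell^\top$ on one factor. Each $\ell$ is used once. Moreover, when the product is expanded in the standard basis, each variable $x_i$ is the index of some factor at some stage.

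A connected bridgeless graph is built from its root by successively adding ears, that is, paths or cycles whose endpoints are old and whose other vertices are new. Suppose an ear joins $i$ to $j$, and $x_i$ appears no later than $x_j$. At the stage where $x_i$ appears, copy it with $V$ and apply the operators of the ear to the copy. Carry this extra factor unchanged until $x_j$ appears, and merge the two with $V^*$. This proves the claim by induction.

The bound is now immediate. Convergence follows because tensoring with the identity and taking products preserve strong convergence of sequences.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ohm}}

The first assertion is Proposition~\ref{prop:zero} with $K=M$. Put $\Sigma=\Sigma_J(M)$ and
\[
A_J:=I+\Pi_J(M).
\]

Let $B$ be the matrix of $\nabla$ on functions vanishing at a fixed vertex, so that $M=B(B^\top B)^{-1}B^\top$. A square submatrix $B_T$ formed by the rows in $T$ has determinant $\pm1$ if $T$ is a spanning tree, and $0$ otherwise. For a tree, $P_T\mu=BB_T^{-1}\mu|_T$.

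Let $\mu$ be a flow, let $\nu$ be any form, and put $\tilde B=(I+\mu\nu^\top)B$. Then $B^\top\tilde B=B^\top B$, and $\det\tilde B_T=(1+\nu^\top P_T\mu)\det B_T$ for every tree. By the Cauchy--Binet formula,
\[
\E_0\Big[(1+\nu^\top P_T\mu)\prod_e(1+t_e\omega_e)\Big]=\frac{\det(B^\top(I+t)\tilde B)}{\det(B^\top B)}=\det\big(I+t(M+\mu\nu^\top M)\big).
\]
By linearity in the weight,
\[
\E_0\big[(1+\nu^\top P_T\mu)e^{H_J}\big]=Z_J(M+\mu\nu^\top M)=Z_J(M)\,(1+\nu^\top M\Sigma\mu).
\]
So $\overline P\mu=M\Sigma\mu$ for flows. Since $P_T$ fixes gradients, we obtain
\[
\overline P=M+M\Sigma(I-M).
\]
In particular $\|\overline P\|\le2$ and $I-\overline P=(I-M\Sigma)(I-M)$. As $A_J(I-M\Sigma)=I-M\Sigma+\Sigma$, we get $MA_J(I-\overline P)=M(I-M)=0$. This is the statement about flows.

Transposing gives $A_JM=\overline P^\top A_JM$. The range of $\overline P^\top$ thus contains the range of $A_JM$, and the two have the same dimension. This is the statement about gradients.\qed

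\subsection{Proof of Theorem~\ref{thm:hom}}

Let $\overline M$ be the orthogonal projection onto the closed span of the forms $\nabla\delta_x$ on $\Z^d$. We call real symmetric matrices $K_\eps$, indexed by finite sets of edges, \emph{admissible on $\Omega$} if $\|K_\eps\|\le3$ and the following holds: whenever $\eps x_\eps\to p\in\Omega$, the translates of $K_\eps$ by $-x_\eps$ converge strongly to $\overline M$.

The transfer current matrices of graphs filling $\Omega$ are admissible. Indeed, their translates eventually fix each $\nabla\delta_x$ and annihilate the unit flow around each plaquette. By the Fourier transform, these forms span a dense subspace.

We prove a slightly more general statement, which we need for Theorem~\ref{thm:cum}.

\begin{proposition}\label{prop:local}
For translation-invariant $J$ of finite range with $\|J\|<1$ there are matrices $\pi(J)$, holomorphic in $J$ and of norm at most $1/4$, with the following property. Let $K_\eps$ be admissible on $\Omega$. Let $J^\eps$ be interactions on the same edge sets, with uniformly bounded range and $\|J^\eps\|\le\theta<1$. Suppose that, whenever $\eps x_\eps\to p\in\Omega$, the translates of $J^\eps$ by $-x_\eps$ converge coefficientwise to a translation-invariant interaction $J^p$. Then $\Pi_{J^\eps}(K_\eps)$ converges macroscopically on $\Omega$ to multiplication by $p\mapsto\pi(J^p)$.
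\end{proposition}

\begin{proof}
\textbf{Step 1.} We expand $\Pi_{\lambda J}(K)=\sum_{k\ge1}\lambda^k\Pi^k$ in diagrams. In this step all identities are between formal power series in $\lambda$. Put
\begin{equation}\label{eq:v}
v_S=\sum_{k\ge1}\frac{\lambda^k}{k!}\sum J_{S_1}\cdots J_{S_k},
\end{equation}
where the inner sum is over the sequences with union $S$ whose overlap graph is connected. Expand $e^{\lambda H_J}$ and group the sets into overlapping components. This gives
\[
Z_{\lambda J}(K)=\sum_{m\ge0}\frac1{m!}\sum_{S_1,\dots,S_m}\prod_{i=1}^mv_{S_i}\sum_\tau\sign(\tau)\prod_eK(e,\tau e).
\]
Here $\tau$ permutes the elements $e$ of the formal disjoint union $S_1\sqcup\dots\sqcup S_m$. We need not require the $S_i$ to be disjoint, since a determinant with a repeated row vanishes.

Each term defines a multigraph on $\{1,\dots,m\}$, with one \emph{line} for each pair $(e,\tau e)$. By the exponential formula, $\log Z_{\lambda J}$ is the sum of the connected terms. Hence $\Sigma(f,e)=\partial\log Z_{\lambda J}/\partial K(e,f)$ is the sum over connected terms with one marked line $(e,f)$, whose factor $K(e,f)$ is omitted.

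Delete the marked line. The graph stays connected, because that line lies on a closed trail, given by its cycle of $\tau$. For the same reason no line of another cycle is a bridge. So all bridges lie on the remainder of the marked cycle, which is a trail from $f$ to $e$.

Let $\Pi'$ be the sum of the terms without bridges. In any other term, cut the first bridge $(e',f')$ along this trail. We get a bridgeless term of $\Sigma(f,e')$, the factor $K(e',f')$, and an arbitrary term of $\Sigma(f',e)$. This is a bijection once the vertex labels are distributed, and that distribution accounts for the factorials. It splits one cycle in two, so the sign changes. Therefore $\Sigma=\Pi'-\Pi'K\Sigma$, which means $\Pi'=\Pi$.

\medskip
\textbf{Step 2.} Fix $k$. The sets $S_i$ that contribute to $\Pi^k$ have bounded diameter. We write $S_i=x_i+\tilde S_i$, with $x_i\in\Z^d$ and $\tilde S_i$ in a finite list of shapes. So $\Pi^k$ is a finite linear combination of diagrams in which the shapes, the orders in $\lambda$ of the $v_{S_i}$, the permutation and the marked line are fixed, and only the positions $x_i$ are summed.

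Fix one such diagram. Its lines carry matrices $(x,y)\mapsto K_\eps(x+\tilde e,y+\tilde f)$, of norm at most $3$. Its vertices carry bounded weights, which we regard as loops carrying diagonal matrices. Let $D_\eps(x,y)$ be its value when the vertices containing the two marked edges are placed at $x$ and $y$.

For $s\in\ell^\infty(\Z^d)$, the sum $\sum_ys(y)D_\eps(x,x+y)$ is of the form considered in Lemma~\ref{lem:graph}, with one more loop carrying $\operatorname{diag}(s)$. This has two consequences.
\begin{enumerate}
\item The rows of $D_\eps$ are bounded in $\ell^1$, uniformly in $x$ and $\eps$.
\item If $\eps x_\eps\to p\in\Omega$, then $D_\eps(x_\eps,x_\eps+\cdot)$ is weakly Cauchy in $\ell^1$. By Schur's theorem it converges in $\ell^1$. The limit is a homogeneous polynomial of degree $k$ in $J^p$.
\end{enumerate}
Both statements also hold for columns. Let $c(J^p)$ be the sum of the limiting row.

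Let $\phi\in C_c(\Omega)$, and let $\mathcal K\subset\Omega$ be a compact neighbourhood of its support. By the second statement and compactness,
\[
\sum_yD_\eps(x,y)\phi(\eps y)-c(J^{\eps x})\phi(\eps x)\to0\quad\text{uniformly for }\eps x\in\mathcal K .
\]
For $\eps x\notin\mathcal K$ this function of $x$ is bounded. Its $\ell^1$ norm there is $o(\eps^{-d})$, by the second statement for columns. So its squared $\ell^2$ norm over all of $\Z^d$ is $o(\eps^{-d})$.

Summing over diagrams, $\iota_\eps\Pi^k\iota_\eps^*\phi\to\pi^k(J^{\,\cdot})\phi$ for all $\phi\in C_c(\Omega;\C^d)$. Here $\pi^k$ is a matrix-valued homogeneous polynomial of degree $k$.

\medskip
\textbf{Step 3.} By Lemma~\ref{lem:Pi} and Cauchy's estimate, $\|\Pi^k\|\le\theta^k/4$. So the convergence extends to $\phi\in L^2(\Omega;\C^d)$ and may be summed over $k$. Applying it to a fixed $J$ in large boxes shows that $\|\pi^k(J)\|\le\|J\|^k/4$, and that $\pi=\sum_k\pi^k$ has norm at most $1/4$.
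\end{proof}

For $J$ of finite range put $\sigma(J)=I+\pi(J)$. The proposition then gives the convergence in Theorem~\ref{thm:hom}.

A general translation-invariant $J$ is the limit in norm of its truncations to finite range. By \eqref{eq:freeze} and the last bound of Lemma~\ref{lem:Pi}, the matrices $A$ of the truncations converge to $A_J$ in norm, uniformly in the graph and the boundary condition. So the matrices $\sigma$ of the truncations converge, and their limit $\sigma(J)$ has the required property. Holomorphy passes to this bounded limit.

Symmetry and reality are inherited from $A_J$. Finally, a symmetry of $\Z^d$ acts on forms by a signed permutation. If it preserves $J$, it commutes with $A_J$ on a symmetric box with constant boundary condition, and hence with $\sigma(J)$. A matrix that commutes with all lattice symmetries is scalar.\qed

\subsection{Proofs of Theorem~\ref{thm:sle} and Corollary~\ref{cor:branches}}

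The proof has five steps. Step 1 shows that the curves are tight. Step 2 computes the limit of an observable, and Step 3 deduces the convergence of the driving function. Steps 4 and 5 exclude excursions of the curve that the driving function cannot see.

\subsubsection*{Step 1. Tightness}

In this step we use lattice units. Fix $\ell>0$ and a vertical strip of integer width $n\ge\ell/\eps$, say $\mathcal S=(0,n)\times\R$. Call the edges of $T\cup\alpha$ \emph{open}. A \emph{cluster} is a connected component of the open edges that meet $\mathcal S$. Let $C_1,\dots,C_N$ be the clusters that touch both boundary lines of $\mathcal S$, listed from bottom to top.

\begin{lemma}\label{lem:cross}
$\E_J[N]$ stays bounded as $\eps\to0$.
\end{lemma}

\begin{proof}
Let $\xi_i$ be the lowest path in $C_i$ that crosses $\mathcal S$. For $i<j$, let $R_{ij}$ be the closed region of the strip between $\xi_i$ and $\xi_j$. Call $(i,j)$ \emph{thin} if $R_{ij}$ has area at most $\theta n^2$ and does not meet $\partial D^\eps$ in the middle part $[n/8,7n/8]\times\R$. The small constant $\theta$ is chosen below. We show that a thin pair is unlikely to have another crossing cluster in between.

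\emph{Conditioning.} Fix a possible value $(\xi,C)$ of $(\xi_i,C_j)$ for a thin pair, and let $R$ be the corresponding region. Let $\mathcal A$ be the event that $(\xi_i,C_j)=(\xi,C)$ for some $i<j$. Let $Q$ be the set of edges of $\Z^2$ with midpoint in the interior of $R$ and with no endpoint in $C$. Then $|Q|\le2\theta n^2$.

The event $\mathcal A$ depends only on the edges on or below $\xi$ and the edges touching $C$. So it is determined by the edges outside $Q$. Every point of $R$ in the middle part is joined inside $R$, by a vertical segment, to an open edge. Hence that part of $R$ lies in $D^\eps$, and the edges of $Q$ in it belong to $E$.

Each integer column $x$ of the middle part contains a vertical segment from $\xi$ to $C$ whose interior avoids both. Fix one, and let $w_x$ be its last vertex before $C$. The piece $s_x$ from $w_x$ to $\xi$ consists of edges of $Q$.

For $m=1,2,3$, let $\chi_m$ be the function of the first coordinate that equals $0$ within distance $n/20$ of $mn/4$, equals $1$ beyond distance $n/10$, and is linear in between. The three sets $\{\chi_m<1\}$ are disjoint and lie in the middle part. Let $x_m$ be a uniformly chosen integer column with $\chi_m=0$, independent of the tree. Finally, let $Y_\xi(w)$ be the first vertex of $\xi$ on the open path from $w$ to $\xi$. We claim that
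\begin{equation}\label{eq:attach}
\E_J\big[\chi_m(Y_\xi(w_{x_m}))\,\big|\,\text{edges outside }Q\big]\le C_0\theta\quad\text{on }\mathcal A,
\end{equation}
for an absolute constant $C_0$.

\emph{Proof of \eqref{eq:attach}.} Put $\mu=\one_Q\nabla\chi_m$, so that $\|\mu\|\le20|Q|^{1/2}/n$. At a vertex in the interior of $R$ and outside $C$, all open edges lie in $Q$. So the open path from $w_x$ to $\xi$ can switch between $Q$ and its complement only on the boundary lines of $\mathcal S$, where $\chi_m=1$. If $\chi_m(w_x)=0$, the sum of $\mu$ along this path is therefore $\chi_m(Y_\xi(w_x))$ or $1$. In both cases it is at least $\chi_m(Y_\xi(w_x))$.

The conditional law is an interacting tree on a graph with edge set $Q\cap E$. In that graph the sum just considered equals the sum of $P_T\mu$ along $s_x$. The segments $s_x$ are disjoint, so Theorem~\ref{thm:ohm} gives
\[
\sum_{x:\,\chi_m(x)=0}\E_J\big[\chi_m(Y_\xi(w_x))\,\big|\,\cdot\,\big]\le\sum_{e\in Q\cap E}|\overline P\mu(e)|\le2|Q|^{1/2}\|\mu\|\le80\,\theta n .
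\]
There are at least $n/11$ such columns, which proves \eqref{eq:attach}.

\emph{A cluster in between.} On $\mathcal A$, let $\mathcal B$ be the event $j\ge i+2$. For a fixed path $\xi'$, the event $\mathcal A\cap\mathcal B\cap\{\xi_{i+1}=\xi'\}$ is determined by the edges outside the set $Q'\subseteq Q$ defined by $(\xi',C)$. Each $s_x$ meets $\xi'$, and its piece from $w_x$ to the first meeting lies in $Q'$. So on this event \eqref{eq:attach} also holds with $\xi'$ and $Q'$, and with the same vertices $w_x$.

The disjoint subtrees $\xi$ and $\xi'$ of $T\cup\alpha$ are joined by a unique shortest open path, with endpoints $p\in\xi$ and $p'\in\xi'$. Every vertex $w$ has $Y_\xi(w)=p$ or $Y_{\xi'}(w)=p'$. So two of the three vertices $w_{x_m}$ have the same image under $Y_\xi$ or under $Y_{\xi'}$. As the sets $\{\chi_m<1\}$ are disjoint, on $\mathcal B$ one of the six numbers $\chi_m(Y_\xi(w_{x_m}))$, $\chi_m(Y_{\xi'}(w_{x_m}))$ equals $1$. Hence
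\[
\PP_J(\mathcal B\mid\mathcal A)\le6C_0\theta=1/3,\qquad\text{on choosing }\theta=1/(18C_0).
\]

\emph{Counting.} Let $N'$ be the number of thin pairs with $j\ge i+2$. Summing over $(\xi,C)$ gives $\E_JN'\le\frac13(\E_JN'+\E_JN)$, that is, $\E_JN'\le\frac12\E_JN$.

On the other hand, all but boundedly many pairs $(i,i+2)$ are thin. Indeed, the total area of the regions $R_{i,i+2}$ is $O(n^2)$. Also, since the boundary curves converge, only boundedly many components of $\alpha\cap\mathcal S$ and of $(\partial D^\eps\setminus\alpha)\cap\mathcal S$ reach the middle part. Each of them lies in one cluster or avoids all open edges, so it meets at most three of these regions. Thus $N'\ge N-C$, and $\E_JN\le2C$.
\end{proof}

Each traversal of the wider strip $[-1,n+1]\times\R$ by $\gamma^\eps$ runs alongside an open walk, and hence alongside one of the $C_i$. The traversals cut the wider strip into regions. A cluster lies in one region, so it is adjacent to at most two traversals. Hence there are at most $2N$ traversals. The same holds for horizontal strips.

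In macroscopic units, a piece of $\gamma^\eps$ of diameter $\delta$ traverses one of a finite list of strips depending only on $\delta$. So for every $\delta$, the number of pieces of diameter at most $\delta$ needed to partition $\gamma^\eps$ is tight. By the compactness criterion of \cite[Section 2]{AB}, the laws of $\gamma^\eps$ are tight.

\subsubsection*{Step 2. The observable}

From now on we draw the lattice as $\eps L\Z^2$ and drop $L$ from the notation. We assume that $\alpha$ runs counterclockwise; otherwise use anticonformal maps. A \emph{uniformizing map} of a Dobrushin domain is a conformal map $\varphi:\HH\to D$ with $\varphi(0)=a$ and $\varphi(\infty)=b$. Call $(D,\varphi)$ \emph{$c$-regular} if $D$ lies in the disc of radius $1/c$ about the origin and $\dist(\varphi(i),\partial D)\ge c$. By comparison with an annulus, in a $c$-regular domain:
\begin{equation}\label{eq:hit}
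\begin{gathered}
\text{a set of small diameter $s$ that touches $\partial D$ is hit by Brownian motion from $\varphi(i)$,}\\
\text{stopped on $\partial D$, with probability at most }C(c)/\log(1/s).
\end{gathered}
\end{equation}
For $w\in\HH$ put
\[
\Phi(w)=\log\frac{\sqrt w-1}{\sqrt w+1},\qquad h(w)=\frac1\pi\operatorname{Im}\Phi(w).
\]
The function $h$ is harmonic and takes values in $(0,1)$. It equals $1$ on $(0,1)$ and $0$ on $(1,\infty)$, has zero normal derivative on $(-\infty,0)$, and tends to $0$ at infinity.

\begin{proposition}\label{prop:obs}
Fix $c>0$ and a compact set $\mathcal K\subset\HH$. As $\eps\to0$,
\[
\eps^2\sum_{z\in\varphi(\mathcal K)}\Big|\PP_J(z\preceq v)-h\big(\varphi^{-1}(z)/y\big)\Big|\to0,\qquad y:=\varphi^{-1}(v),
\]
where the sum is over primal vertices. The convergence is uniform over $c$-regular domains, boundary conditions, and vertices $v\in\alpha$ with $y\le1/c$. The mirror statement holds for the dual tree and $v\in\beta$.
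\end{proposition}

\begin{proof}
It suffices to consider a sequence along which $\varphi_\eps$ converges locally uniformly to a conformal map $\varphi:\HH\to\Omega$, and $y_\eps\to y\in[0,1/c]$. We read $h(\cdot/0)$ as $0$. The graphs fill $\Omega$. Fix $0<y_1<y_2$.

\emph{Boundary data.} A curve in $\overline D$ from $\varphi_\eps([0,y_1])$ to $\varphi_\eps([y_2,\infty])$ separates $\varphi_\eps((y_1,y_2))$ from $\varphi_\eps((-\infty,0))$. Its hitting probability is thus bounded below, so by \eqref{eq:hit} its length is at least some $s_0>0$. Put $\chi=(1-\rho/s_0)_+$, where $\rho$ is the distance inside $\overline D$ to $\varphi_\eps([0,y_1])$. Then $\chi=1$ on the first arc and $\chi=0$ on the second. Also $|\nabla\chi|=O(\eps)$ on $E\cup\alpha$, so $\|\nabla\chi\|=O(1)$.

Let $Y(z)$ be the first vertex of $\alpha$ on the tree path from $z$, and put $u_\eps(z)=\E_J[\chi(Y(z))]$. The function $\chi-\chi\circ Y$ vanishes on $\alpha$, and its gradient agrees with $\nabla\chi$ on $T$. So that gradient is $P_T\nabla\chi$, and
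\[
\nabla u_\eps=(I-\overline P)\nabla\chi\quad\text{on }E.
\]
By Theorem~\ref{thm:ohm}, $A_J\nabla u_\eps$ is a flow. By planar duality it is the gradient, on the dual edges, of a function $u_\eps^*$ that vanishes on $\beta$. Both $\nabla u_\eps$ and $\nabla u^*_\eps$ are bounded in $\ell^2$.

\emph{Compactness.} Fix any triangulation of $\overline D$ as in Section~\ref{sec:notation}. Give each dual vertex the value of $u_\eps$ at one primal vertex joined to it by a side in $\overline D$, and interpolate linearly on triangles. Since $D$ is a Jordan domain, the triangles around a dual vertex form a single fan. Consecutive primal vertices of that fan are joined by edges of $E\cup\alpha$. So the extension has bounded Dirichlet integral. Extend $u_\eps^*$ in the dual manner.

By conformal invariance, $u_\eps\circ\varphi_\eps$ and $u^*_\eps\circ\varphi_\eps$ have bounded Dirichlet integrals in $\HH$. The first takes values in $[0,1]$. The second eventually vanishes on each compact part of $(-\infty,0)$, because by \eqref{eq:hit} the preimages of the two end sides shrink to $0$ and $\infty$. Along a subsequence both converge weakly in $H^1$ of every half-disc, to limits $u\circ\varphi$ and $u^*\circ\varphi$. The convergence is strong in $L^2$, and traces converge. So $u\circ\varphi$ has trace $1$ on $(0,y_1)$ and $0$ on $(y_2,\infty)$, while $u^*\circ\varphi$ has trace $0$ on $(-\infty,0)$.

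\emph{Identification.} In the original coordinates, $\iota_\eps\nabla u_\eps$ is bounded in $L^2(\R^2)$ and converges weakly to $\nabla u$ on $\Omega$. Since $A_J$ is symmetric, Theorem~\ref{thm:hom} shows that $\iota_\eps A_J\nabla u_\eps$ converges weakly to $\sigma\nabla u$ there. Hence $\sigma\nabla u=\mathcal R\nabla u^*$, where $\mathcal R$ is a rotation by a right angle. As $L\mathcal RL=(\det L)\mathcal R$, in the present coordinates this reads $\nabla u=(\det L)\mathcal R\nabla u^*$.

So $u$ and a multiple of $u^*$ are conjugate harmonic functions. By odd reflection of $u^*\circ\varphi$, the function $u\circ\varphi$ is smooth up to $(-\infty,0)$, with zero normal derivative. Therefore $w\mapsto u(\varphi(w^2))$ extends by even reflection from the first quadrant to a bounded harmonic function on $\HH$. The Poisson formula gives
\[
h(\cdot/y_1)\le u\circ\varphi\le h(\cdot/y_2).
\]
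For small $\eps$ we have $u_\eps(z)\le\PP_J(z\preceq v)$ if $y_2<y$, and $u_\eps(z)\ge\PP_J(z\preceq v)$ if $y_1>y$. Letting $y_1,y_2\to y$ proves the primal statement.

For the dual tree, $P_{T^*}=I-P_T^\top$. The analogous function $u^*_\eps$ on dual vertices thus has gradient $\overline P^\top\nabla\chi$. By Theorem~\ref{thm:ohm} this equals $A_J\nabla u_\eps$ for a function $u_\eps$ that vanishes on $\alpha$. The rest of the argument is unchanged, with the two functions exchanged.
\end{proof}

\subsubsection*{Step 3. The driving function}

By Rad\'o's theorem \cite[Theorem 2.11]{Pom} we can choose uniformizing maps $\varphi_\eps$ of $D^\eps$ that converge uniformly on $\overline\HH\cup\{\infty\}$ to a uniformizing map of $D$. Let $g^\eps_k$ be the hydrodynamically normalized map from $\varphi_\eps^{-1}(D_k)$ to $\HH$, and let $2t_k$ be the capacity of the complement. Put
\[
\psi_k=g^\eps_k\circ\varphi_\eps^{-1},\qquad W_k=\psi_k(a_k).
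\]
The domain $D_{k+1}$ is cut from $D_k$ by a crosscut contained in $\partial\Delta_{k+1}$. Growing these crosscuts in turn gives a Loewner chain that passes through all the $g_k^\eps$. Its driving function $W^\eps$ is piecewise continuous.

Let $k_R$ be the first $k$ with $t_k\ge R$ or $|W_k|\ge R$. If $t_k$ and $|W_k|$ are at most $R+1$, the Loewner equation and Koebe's theorem show that $D_k$, with the map $w\mapsto\psi_k^{-1}(W_k+w)$, is $c(R)$-regular. By \eqref{eq:hit}, $\psi_k(\Delta_{k+1})$ then has diameter $o(1)$, uniformly. So does the image of each boundary edge lying in a bounded interval. By (L1), up to $k_R$ the increments of $t_k$ and $W_k$ are $o(1)$, and $W^\eps=W_k+o(1)$ on $[t_k,t_{k+1}]$.

Fix a small $\delta>0$ and a stopping time $k\le k_R$. Let $k'$ be the first later time at which $t:=t_{k'}-t_k\ge\delta^2$ or $w:=W_{k'}-W_k$ has $|w|\ge\delta$. At time $k$ choose $v\in\alpha_k$ with $\psi_k(v)-W_k=1+o(1)$. For $\zeta\in\{i,4i\}$, let $\mathcal Z$ be the set of vertices $z$ with $|\psi_k(z)-W_k-\zeta|<\delta^3$. It has at least $c(\delta,R)\eps^{-2}$ elements. By (L1), $v\in\alpha_{k'}$ and $\mathcal Z\subset D_{k'}$.

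The conditional expectation of the fraction of $z\in\mathcal Z$ with $z\preceq v$ is a martingale. Apply Proposition~\ref{prop:obs} at the times $k$ and $k'$, and use the Loewner equation. For small $\eps$ we get
\[
\E_J\Big[h\Big(\frac{\zeta-w+2t/\zeta}{1-w+2t}\Big)\,\Big|\,a_0,\dots,a_k\Big]=h(\zeta)+O(\delta^3).
\]
The argument of $h$ equals $\zeta+(\zeta-1)(w+w^2)-2t(\zeta^2-1)/\zeta+O(\delta^3)$. Since $\Phi'(\zeta)=\zeta^{-1/2}/(\zeta-1)$, the corresponding increment of $\Phi$ is
\[
\zeta^{-1/2}\Big(w+\frac{\zeta+1}{4\zeta}\,(w^2-8t)\Big)+O(\delta^3).
\]
Taking imaginary parts at $\zeta=i$ and $\zeta=4i$ gives two independent linear relations. Hence
\[
\E_J[w\mid a_0,\dots,a_k]=O(\delta^3),\qquad\E_J[w^2-8t\mid a_0,\dots,a_k]=O(\delta^3).
\]
We also have $|w|\le2\delta$, $t\le2\delta^2$ and $t+w^2\ge\delta^2$. These are the inputs of the Skorokhod embedding argument in \cite[Section 3.3]{LSW}. It shows that $W^\eps$ converges in law to $\sqrt8B$, uniformly up to the time $t_{k_R}$. As $R$ is arbitrary, the convergence is locally uniform.

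\subsubsection*{Step 4. Boundary vertices are swallowed on time}

While a vertex $v$ belongs to $\alpha_k$, its image $\psi_k(v)$ follows the Loewner equation. Put $X_k(v)=\psi_k(v)-W_k>0$. Once $v$ has left $\alpha_k$ it never returns.

Fix $r\ge0$ and $x>0$. At the first $k$ with $t_k\ge r$, let $v=v(r,x)$ be a vertex of $\alpha_k$ with $X_k(v)$ closest to $x$. Let $\tau_\eps(r,x)$ be the capacity time at which it leaves. For $\theta'>0$, let $\tau_\eps'$ be the first time $t_k\ge r$ with $v\in\alpha_k$ and $X_k(v)\le\theta'$, and $\tau'_\eps=\infty$ if there is none.

\begin{lemma}\label{lem:swallow}
For all $\rho,R>0$,
\[
\lim_{\theta'\to0}\limsup_{\eps\to0}\PP_J\big(\tau'_\eps+\rho<\min(\tau_\eps(r,x),t_{k_R})\big)=0 .
\]
The same holds on the dual side.
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the set of vertices in the image under $\varphi_\eps$ of a unit disc, placed so high in $\HH$ that the hulls stay at distance at least $1$ from it until $k_R$. Once $v$ is chosen, the conditional expectation of the fraction of $z\in\mathcal Z$ with $z\preceq v$ is a non-negative martingale.

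While $v\in\alpha_k$ and $k\le k_R$, Proposition~\ref{prop:obs} identifies this martingale, up to $o(1)$, with the average of $h((\psi_k(z)-W_k)/X_k(v))$ over $\mathcal Z$. The points $\psi_k(z)-W_k$ stay in a compact subset of $\HH$, and $X_k(v)$ is bounded. So the average is bounded below if $X_k(v)\ge\theta$, for any fixed $\theta>0$, and it tends to $0$ with $X_k(v)$. By Doob's inequality, the probability that $X_k(v)$ rises from $\theta'$ to $\theta$ in this period tends to $0$ as $\eps\to0$ and then $\theta'\to0$.

If instead $X_k(v)\le\theta$ during a capacity time $\rho$, then $\psi_k(v)$ increases by at least $\rho/\theta$ for small $\eps$. During that time $|\psi_k(v)|\le R+1+\theta$. This is impossible when $\theta$ is small enough.
\end{proof}

\subsubsection*{Step 5. Identification of the curve}

By Steps 1 and 3, every sequence $\eps\to0$ has a subsequence and a coupling with the following almost sure properties. The curves $\gamma^\eps$, suitably parametrized by $[0,1]$, converge uniformly to a curve $\gamma$, and $W^\eps\to W=\sqrt8B$ locally uniformly. Let $g_t$ and $\Gamma$ be the Loewner chain and the $\SLE_8$ driven by $W$. We use $\varphi_\eps^{-1}$ to regard curves and vertices as lying in $\overline\HH\cup\{\infty\}$. It remains to show that $\gamma$ is a reparametrization of $\Gamma$.

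Let $G^{r,x}$ solve the Loewner equation from $G^{r,x}_r=W_r+x$, and let $\tau(r,x)$ be the time at which it meets $W$. By (L2), $\min(\tau_\eps(r,x),\tau'_\eps)\le\tau(r,x)$ for small $\eps$, whatever $\theta'$ is. By Lemma~\ref{lem:swallow}, after passing to a further subsequence, almost surely
\begin{equation}\label{eq:ontime}
\limsup_{\eps\to0}\tau_\eps(r,x)\le\tau(r,x)\quad\text{for all rational }r\ge0,\ x>0,
\end{equation}
and likewise on the dual side. The rest of the argument is deterministic, and we pass to subsequences freely.

\begin{lemma}\label{lem:slip}
Let $k\le k'$, and let $v\in\alpha_k\cap\alpha_{k'}$ or $v\in\beta_k\cap\beta_{k'}$, all depending on $\eps$. Suppose that $t_k\to s$, $t_{k'}\to t$, $\psi_k(v)\to p$ and $\psi_{k'}(v)\to q$, with finite limits. Then $g_s^{-1}(p)=g_t^{-1}(q)$.
\end{lemma}

\begin{proof}
Take $v$ primal. By (L1), the trajectory of the image of $v$ converges along a subsequence to a continuous function $G$ on $[s,t]$, with $G_s=p$ and $G_t=q$. We may assume $s<t$.

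Take rationals $r\in(s,t)$ and $x>G_r-W_r$. The vertex $v(r,x)$ lies between $v$ and $b$ on the boundary, so it leaves no earlier than $v$. By \eqref{eq:ontime}, $\tau(r,x)\ge t$. By (L2), the trajectory of the image of $v(r,x)$ converges to $G^{r,x}$ on $[r,t)$. The Loewner flow decreases distances between real points to the right of the driving function. Hence, for $r'\in[r,t)$,
\[
0\le G^{r,x}_{r'}-G_{r'}\le W_r+x-G_r .
\]
Moreover $g_{r'}^{-1}(G^{r,x}_{r'})=g_r^{-1}(W_r+x)$. Letting $x\downarrow G_r-W_r$ gives $g_{r'}^{-1}(G_{r'})=g_r^{-1}(G_r)$. The continuity in (L3) extends this to the endpoints $s$ and $t$.
\end{proof}

Let $u_\infty$ be the first parameter at which $\gamma=\infty$, and let $u<u_\infty$. The discrete hulls at parameters tending to $u$ converge to $\gamma[0,u]$ in the Hausdorff distance. By Carath\'eodory's theorem their capacity times converge to a limit $t(u)$, which is continuous and non-decreasing in $u$. By (L2), the unbounded component of $\HH\setminus\gamma[0,u]$ is $\HH\setminus\Gamma[0,t(u)]$. In particular $t(u)\to\infty$ as $u\uparrow u_\infty$. We record two facts.

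\begin{itemize}
\item[(a)] \emph{If $u_1$ is the smallest parameter with $t(u_1)=t$, then $\gamma(u_1)=\Gamma(t)$.}

This is clear for $t=0$. Otherwise, for each $u<u_1$ the hull grows strictly between $u$ and $u_1$. So $\gamma(u,u_1]$ meets $\Gamma[t(u),t]$, and we let $u\uparrow u_1$.

\item[(b)] \emph{Let the steps $k'$ have parameters tending to $u<u_\infty$. Let $v\in\alpha_{k'}\cup\beta_{k'}$ with $\psi_{k'}(v)\to q\in\R$, and put $z=g_{t(u)}^{-1}(q)$. Then every limit point of $v$ is either $z$, or $\gamma(u')$ for some $u'\le u$ with $\Gamma(t(u'))=z$.}

Apply Lemma~\ref{lem:slip}, with $k$ the first step at which $v$ is on the boundary. If $k=0$, then $v\to p=z$. Otherwise $v$ is an endpoint of the side of $a_k$. Then $v\to\gamma(u')$ for some $u'\le u$, with $s=t(u')$ and $p=W_s$. So $\Gamma(t(u'))=z$.
\end{itemize}

We now show that
\begin{equation}\label{eq:same}
\gamma(u)=\Gamma(t(u))\quad\text{for all }u<u_\infty .
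\end{equation}
If not, there are $z\in\overline\HH$ and $\rho>0$ such that the relatively closed set
\[
\mathcal U=\{u<u_\infty:\ \Gamma(t(u))=z,\ |\gamma(u)-z|\ge\rho\}
\]
is non-empty. Let $u_2=\min\mathcal U$ and $t=t(u_2)$. Let $u_1$ be the smallest parameter with $t(u_1)=t$. By (a), $u_1<u_2$.

Let $k_1$ and $k_2$ be the steps at these parameters. By (L1), the hull added between them has radius $o(1)$ about $W_{k_1}$. By Wolff's lemma \cite[Proposition 2.2]{Pom}, this hull lies in a half-disc of radius $o(1)$ about $W_{k_1}$ whose semicircle is mapped by $(g^\eps_{k_1})^{-1}$ to an arc of length $o(1)$.

The image of the closed half-disc contains $a_{k_2}$, which converges to $\gamma(u_2)$. So the boundary of this image contains a point at distance at least $\rho-o(1)$ from $z$. That boundary consists of the short arc and a piece of $\partial D_{k_1}$. Hence there are vertices $v\in\alpha_{k_1}\cup\beta_{k_1}$ with $\psi_{k_1}(v)\to W_t$ and $|v-z|\ge\rho-o(1)$. Since $g_t^{-1}(W_t)=z$, fact (b) gives $u'\le u_1$ with $u'\in\mathcal U$. This contradicts the choice of $u_2$ and proves \eqref{eq:same}.

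By \eqref{eq:same}, the two alternatives in (b) coincide. Near infinity, (L1) bounds $|(g_k^\eps)^{-1}(q)-q|$. Therefore, whenever $t_k\to t<\infty$,
\begin{equation}\label{eq:bdry}
\psi_k^{-1}\to\varphi\circ g_t^{-1}\quad\text{uniformly on }\R\cup\{\infty\},\qquad\text{where }\varphi=\lim\varphi_\eps .
\end{equation}
The part of $\gamma^\eps$ after step $k$ lies in $\overline{D_k}$, whose diameter is that of its boundary. By \eqref{eq:bdry} and (L3), this diameter tends to $0$ as $\eps\to0$ and then $t\to\infty$. So $\gamma$ is constant on $[u_\infty,1]$. Every subsequential limit is thus $\SLE_8$, which proves Theorem~\ref{thm:sle}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:branches}]
The path from a vertex near $z_i$ is $\alpha_k$, where $k$ is the first step at which this vertex is on the boundary. In the coupling above, $t_k$ converges to the almost surely unique time $t$ with $\varphi(\Gamma(t))=z_i$. By \eqref{eq:bdry}, $\alpha_k$ converges to the curve $\varphi\circ g_t^{-1}([W_t,\infty])$. This is a function of $\Gamma$ that does not depend on $J$.
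\end{proof}

\subsection{Proofs of Theorem~\ref{thm:cum} and Corollary~\ref{cor:degree}}

Let $J_t$ be the interaction on $\G_\eps$ with Hamiltonian $H_J+\sum_it_iO^{i,\eps}(f_i)$, constants omitted. Fix $\theta\in(\|J\|,1)$. There is $t_0>0$ such that $\|\lambda J_t\|$ is bounded by a constant less than $1$ for all $|t_i|\le t_0$, $|\lambda|\le1/\theta$ and small $\eps$. By Proposition~\ref{prop:zero}, the cumulant in \eqref{eq:cum} equals $\sum_{k\ge1}b_k(\eps)$, where $b_k(\eps)$ is the coefficient of $\lambda^kt_1\cdots t_n$ in $\log Z_{\lambda J_t}(M)$. We bound $b_k(\eps)$ uniformly in $\eps$, and then compute its limit.

Let $\M$ be the orthogonal projection of $L^2(\R^d;\C^d)$ onto $\nabla H_0^1(U)$. Then $M\to\M$ macroscopically on $\R^d$. Indeed, gradients of functions in $C_c^\infty(U)$ are strong limits of elements of the ranges of $\iota_\eps M\iota_\eps^*$. Conversely, a weak limit of such elements is the gradient of an $H^1$ function vanishing off $\overline U$, and this function lies in $H_0^1(U)$ because $U$ is smooth. These two facts give strong convergence of the projections.

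\subsubsection*{Step 1. Removing long lines}

Fix $k$. Let $2r$ be the distance from $\supp f_1$ to $\partial U\cup\supp f_2$, and put $\delta=r/(2k+1)$. Assign a point $p\in\R^d$ to the \emph{layer} $\min(2k,\lfloor\dist(p,\supp f_1)/\delta\rfloor)$, and an edge $e$ to the layer of $\eps e^-$. Let $\one_i$ be the indicator of layer $i$. Define
\[
M^0=\sum_{|i-j|\le1}\one_iM\one_j,\qquad N=M-M^0 ,
\]
and define $\M^0$ and $\mathcal N$ from $\M$ in the same way. Then $\|M^0\|\le3$, and the matrices $M^s=M^0+sN$, $s\in[0,1]$, are admissible on $U$. The boundaries of the layers are null sets, so $M^0\to\M^0$ macroscopically.

Let $\eps\le c\delta$, with $c$ small in terms of the ranges of $J$ and the $O^i$. We claim that the coefficient of $\lambda^kt_1\cdots t_n$ in $\log Z_{\lambda J_t}(M^0)$ vanishes. By \eqref{eq:v}, a term contributing to it consists of $k$ interaction sets, connected by overlaps and lines. One set lies in layer $0$ and another in layer $2k$. Each set, and each line of $M^0$, changes the layer by at most one. A connecting chain uses at most $k$ sets and $k-1$ lines, which is not enough. Hence $b_k(\eps)$ is the coefficient of $\lambda^kt_1\cdots t_n$ in
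\begin{equation}\label{eq:diff}
\log Z_{\lambda J_t}(M)-\log Z_{\lambda J_t}(M^0)=\int_0^1\Tr\big(\Sigma_{\lambda J_t}(M^s)\,N\big)\,ds .
\end{equation}

\subsubsection*{Step 2. Trace norm estimates}

We claim that $\|N\|_1\le Ck^{d+2}$ for $\eps\le c\delta$, and that $\iota_\eps N\iota_\eps^*\to\mathcal N$ in trace norm.

The matrix $N$ is the sum of the blocks $\one_iM\one_{\ge i+2}$, $i\le2k-2$, and their transposes. Let $\chi$ be a smooth cutoff at scale $\delta$, equal to $1$ on the layers up to $i$ and vanishing at distance at least $(i+\frac32)\delta$ from $\supp f_1$. If $\mu$ is supported in the layers $\ge i+2$, then $M\mu$ is the gradient of a function that is discrete harmonic within distance $\delta/4$ of $\supp\chi$. By the discrete Caccioppoli inequality, the differences of order $d+1$ of $\chi M\mu$ have $\ell^2$ norm at most $C(\eps/\delta)^{d+1}\|\mu\|$.

Let $(\phi_q)$ be the orthonormal Fourier basis of forms on a discrete torus of side $\lceil C/\eps\rceil$ containing $U_\eps$, and let $|q|$ be the size of the integer frequency. Summation by parts gives $\|\phi_q^*\chi M\one_{\ge i+2}\|\le C\delta^{-d-1}(1+|q|)^{-d-1}$. Therefore
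\[
\one_iM\one_{\ge i+2}=\sum_q(\one_i\phi_q)\big(\phi_q^*\chi M\one_{\ge i+2}\big)
\]
has trace norm $O(k^{d+1})$. Each rank-one term converges in norm after embedding, because $M\to\M$ macroscopically. Dominated convergence in $q$ completes the proof of the claim.

By Lemma~\ref{lem:Pi}, \eqref{eq:diff} is at most $\|N\|_1/7$ in modulus. For $\eps>c\delta$ we interpolate instead between $0$ and $M$. Since $Z(0)=1$, this gives $|\log Z_{\lambda J_t}(M)|\le\|M\|_1/7\le C\eps^{-d}\le Ck^d$. In both cases Cauchy's estimate yields
\begin{equation}\label{eq:dom}
|b_k(\eps)|\le Ck^{d+2}\theta^k\quad\text{uniformly in }\eps .
\end{equation}

\subsubsection*{Step 3. The limit}

Let $\pi_t$ be multiplication by $\pi\big(\lambda J+\lambda\sum_it_if_i(\cdot)\overline{O^i}\big)$ on $U$, and by $0$ elsewhere. Put $\M^s=\M^0+s\mathcal N$. By Proposition~\ref{prop:local} and Lemma~\ref{lem:Pi}, $\Sigma_{\lambda J_t}(M^s)$ converges macroscopically to $\pi_t(I+\M^s\pi_t)^{-1}$. The Neumann series converge uniformly here, since $\|M^s\Pi\|\le3/4$. By Step 2, \eqref{eq:diff} therefore converges boundedly to
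\[
\int_0^1\Tr\big(\pi_t(I+\M^s\pi_t)^{-1}\mathcal N\big)\,ds=\Tr\big[\log(I+\pi_t\M)-\log(I+\pi_t\M^0)\big].
\]
So its Taylor coefficients converge as well.

The supports of the $f_i$ are disjoint, so $\pi_t$ has no mixed derivatives in $t$. Its first derivatives at $t=0$ are $f_iC_i(\lambda)$, for constant matrices $C_i(\lambda)$ with $C_i(0)=0$ and $C_i(1)=C_{O^i}$. Applying $\partial_{t_1}\cdots\partial_{t_n}$ at $t=0$ to the last display gives $\Tr[\mathcal W(\lambda,\M)-\mathcal W(\lambda,\M^0)]$, where
\[
\mathcal W(\lambda,\mathcal K)=(-1)^{n-1}\sum_{(i_1,\dots,i_n)}\prod_{l=1}^n\Big[f_{i_l}C_{i_l}(\lambda)\,\mathcal K(I+\pi_0\mathcal K)^{-1}\Big].
\]

The coefficient of $\lambda^k$ in $\mathcal W(\lambda,\M^0)$ is zero, because each of its terms contains $f_1$, $f_2$ and at most $k$ factors $\M^0$. Let $\mathcal W_k$ be the coefficient of $\lambda^k$ in $\mathcal W(\lambda,\M)$. Then $b_k(\eps)\to\Tr\mathcal W_k$. Cauchy's estimate, applied to $\mathcal W(\lambda,\M)-\mathcal W(\lambda,\M^0)$, also gives $\|\mathcal W_k\|_1\le Ck^{d+2}\theta^k$. With \eqref{eq:dom}, the cumulant converges to
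\[
\sum_k\Tr\mathcal W_k=\Tr\mathcal W(1,\M).
\]

Finally, at $\lambda=1$ the operator $\M(I+\pi_0\M)^{-1}$ sends a vector field $\phi$ to $\nabla u$, where $u\in H_0^1(U)$ solves $\operatorname{div}\sigma\nabla u=\operatorname{div}\phi$. Off the diagonal it has the smooth kernel $\nabla^{(1)}\nabla^{(2)}g_U^\sigma$. Between the disjoint supports it is thus Hilbert--Schmidt, and the trace equals the integral in \eqref{eq:cum}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
Adding $t\overline{\mathcal X}$ to $J$ multiplies the weight by $\prod_ec^{\omega_e}$, where $c=e^{t/d}$. Denote the new quantities by a prime. For $c$ near $1$,
\[
Z'(K)=\det(I+(c-1)K)\;Z_J\big(cK(I+(c-1)K)^{-1}\big).
\]
This is immediate for product weights and follows in general by linearity.

Put $R=(I+(c-1)M)^{-1}=I-M+M/c$, so that $cMR=M$. Differentiating at $K=M$ gives $\Sigma'=(c-1)R+cR\Sigma R$. Hence $I-M\Sigma'=(I-M\Sigma)R$, and
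\[
\Pi'=(c-1)(I+M\Pi)+cR\Pi=(c-1)I+c\Pi .
\]
So $A'=cA_J$, and Theorem~\ref{thm:hom} gives $\sigma(J+t\overline{\mathcal X})=e^{t/d}\sigma(J)$. This proves $C_{\mathcal X}=\sigma/d$. If $\sigma$ is scalar, then $g_U^\sigma=g_U/\sigma$, and $\sigma$ cancels in \eqref{eq:cum}.
\end{proof}

\section{Towards general graphs}\label{sec:general}

We end by recording where the lattice was used. No further result is claimed here.

\begin{description}
\item[Ingredient 1 -- Operator bounds.] Proposition~\ref{prop:zero} and Theorem~\ref{thm:ohm} hold on every finite graph, with the same constants.
\item[Ingredient 2 -- Translation invariance.] In Proposition~\ref{prop:local} we used that translations act transitively on $\Z^d$, so that smooth functions need no corrector. A periodic graph with a larger fundamental domain, or a random ergodic interaction, would require solving a cell problem for $A_J$.
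\item[Ingredient 3 -- Planarity.] Beyond Theorems~\ref{thm:ohm} and~\ref{thm:hom}, the proof of Theorem~\ref{thm:sle} uses the Markov property, planar duality and the bounded local geometry of the lattice. We expect it to carry over to any periodic planar graph for which the second ingredient is available.
\end{description}

\end{document}
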